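\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\sn}{{\mathbb S^{n-1}}}
\newcommand{\Pp}{\Pi^{*}}
\newcommand{\Ps}[1]{\Pi^{*,#1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hm}{\mathcal H}

\begin{document}
\title{Affine Willmore inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sharp affine Willmore inequality is proved for all closed immersed hypersurfaces of $\R^n$, $n\ge3$. It bounds an affine invariant curvature energy from below in terms of the volume of the polar projection body, with equality only for ellipsoids. In $\R^3$, it is much stronger than Willmore's inequality for immersed spheres. The new energy is the limit at $s=3$ of the analytically continued affine fractional perimeter of Haddad and Ludwig. Sharp affine isoperimetric and Sobolev inequalities of order three follow, as does the inequality for radial mean bodies at the endpoint $p=-3$.
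\end{abstract}
\maketitle

\section{Introduction}

Haddad and Ludwig \cite{HL} associated with a set $E\subset\R^n$ and $0<s<1$ the fractional polar projection body $\Ps sE$, whose gauge function is given by
\begin{equation}\label{eq:frac}
\|\xi\|_{\Ps sE}^s=\int_0^\infty t^{-1-s}\,|E\triangle(E+t\xi)|\dd t .
\end{equation}
For $E$ of finite measure and finite fractional perimeter $P_s(E)$, they proved that
\begin{equation}\label{eq:HL}
\Big(\frac{|E|}{|B^n|}\Big)^{\frac{n-s}n}\le\Big(\frac{|\Ps sE|}{|\Ps sB^n|}\Big)^{-\frac sn}\le\frac{P_s(E)}{P_s(B^n)} ,
\end{equation}
where $B^n$ is the unit ball and $|\cdot|$ is volume. The middle term is invariant under volume-preserving affine maps. As $s\to1^-$, the first inequality turns into the projection inequality of Petty \cite{Petty} and Zhang \cite{Zhang} for the polar projection body $\Pp E$, which is the affine form of the isoperimetric inequality.

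The scale of fractional perimeters does not end at $s=1$. For a smooth bounded domain, $P_s(E)$ extends meromorphically in $s$. O'Hara and Solanes \cite{OS} showed that its first three poles are at $s=0,1,3$, and that the residues are multiples of the volume, the surface area, and
\begin{equation}\label{eq:will}
\int_{\partial E}\big(H^2+2|A|^2\big)\dd x .
\end{equation}
Here $A$ is the shape operator, $H$ its trace, and $|A|$ its Hilbert--Schmidt norm. So the Euclidean inequality that comes after the isoperimetric one is Willmore's inequality \cite{Willmore}. Its sharp form in higher dimensions, with $\int H^2$ bounded below in terms of area, is contained in the recent work of Case and Mengesha \cite{CM}.

In this paper we prove its affine form. Let $M$ be a smooth closed hypersurface immersed in $\R^n$, with locally defined unit normal $\nu$, and let $\Gamma_\xi=\{x\in M:\ip{\nu(x)}\xi=0\}$ be its shadow boundary in the direction $\xi$. We define the \emph{polar projection body of order three}, $\Ps3M$, by
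\begin{equation}\label{eq:def}
\|\xi\|_{\Ps3M}^3=\int_{\Gamma_\xi}\frac{\ip{A\xi}\xi^2}{|A\xi|}\dd\Hm^{n-2},
\end{equation}
where the integrand is zero if $A\xi=0$. For a convex hypersurface and a unit vector $\xi$, this is the normal curvature in the direction $\xi$, integrated along the outline of the shadow. The usual polar projection body $\Pp M$ has the gauge function $\frac12\int_M|\ip\nu\xi|\dd x$. For a smooth bounded domain $E$, we write $\Ps3E$ and $\Pp E$ for the bodies of $\partial E$. The volume of $B^k$ is denoted by $\omega_k$.

\begin{theorem}\label{thm:main}
For $n\ge3$ and every closed hypersurface $M$ immersed in $\R^n$,
\begin{equation}\label{eq:main}
\begin{split}
\Big(\frac{|\Pp M|}{|\Pp B^n|}\Big)^{-\frac{n-3}{n(n-1)}}
&\le\Big(\frac{|\Ps3M|}{|\Ps3B^n|}\Big)^{-\frac3n}\\
&\le\frac1{n(n^2-1)\omega_n}\int_M\big(H^2+2|A|^2\big)\dd x .
\end{split}
\end{equation}
The first inequality is an equality if and only if $M$ is embedded as the boundary of an ellipsoid. The second is an equality if and only if $\|\cdot\|_{\Ps3M}$ is constant almost everywhere on $\sn$.
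\end{theorem}

Both terms of the first inequality are invariant under volume-preserving affine maps. No convexity, embeddedness, connectedness or orientability is assumed. For $n=3$, the first term equals $1$, and the Gauss--Bonnet theorem turns \eqref{eq:main} into
\[
1\le\frac{|\Ps3B^3|}{|\Ps3M|}\le\frac1{32\pi}\Big(3\int_MH^2\dd x-8\pi\chi(M)\Big).
\]
For immersed spheres, the outer terms give Willmore's inequality $\int_MH^2\dd x\ge16\pi$. In every dimension, the inequality between the outer terms of \eqref{eq:main} also follows from \cite{CM}. The first inequality does not: the middle term can be arbitrarily close to its value for the sphere while the last term is arbitrarily large for every volume-preserving linear image of $M$ (see Section~\ref{sec:bodies}).

Theorem~\ref{thm:main} compares two affine energies with each other, in the manner of the Aleksandrov--Fenchel inequalities. Together with the Petty projection inequality, it gives the case $s=3$ of \eqref{eq:HL}. It also has a functional form. For $f\in C_c^\infty(\R^n)$ and $\xi\in\sn$, set
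\[
\|\xi\|_{\Ps3f}^3=\int_{\xi^\perp}\ \sum_{t:\,\partial_\xi f(y+t\xi)=0}|\partial_\xi^2f(y+t\xi)|\dd y .
\]

\begin{theorem}\label{thm:sob}
For $n\ge3$ and non-zero $f\in C_c^\infty(\R^n)$,
\begin{align*}
\|f\|_{\frac n{n-3}}&\le\frac{\omega_n}{(n-1)\omega_{n-1}}\,|\Ps3f|^{-\frac3n}\\
&\le\frac{\omega_n}{2(n-1)\omega_{n-1}}\Big(\frac1n\int_\sn\|\partial_\xi^3f\|_1^{-\frac n3}\dd\xi\Big)^{-\frac3n},
\end{align*}
where the norm on the left is $\|f\|_\infty$ for $n=3$. The constant in the first inequality is optimal.
\end{theorem}

The proof of \eqref{eq:HL} in \cite{HL} uses the Riesz rearrangement inequality, whereas we do not symmetrize $M$. Instead, we show that the support function of the projection body satisfies a pointwise Monge--Amp\`ere inequality that involves \eqref{eq:def} (Theorem~\ref{thm:MA}). It comes from applying the isoperimetric inequality to the apparent contour of $M$ in $\xi^\perp$, in the metric given by the Hessian of this support function. We then integrate and use the inequalities of H\"older and Blaschke--Santal\'o. This last step is the standard argument for the $L_p$ affine isoperimetric inequalities \cite{Lutwak,WY}, and the formula for the Hessian is a version of a classical one for zonoids.

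Among recent related results, Abas \cite{Abas} extended the Petty projection inequality to the shadows of Borel sets, and Langharst \cite{Langharst} proved that $\Ps sE$ is convex for convex $E$ and $0<s<1$. Dai and Wang \cite{DW} derived from Minkowski's second inequality a strengthening of Petty's inequality for convex bodies that involves an anisotropic mean curvature. We know of no earlier affine version of Willmore's inequality.

In Section~\ref{sec:limit}, we continue \eqref{eq:frac} to $1<s<3$ for smooth convex bodies and identify $\Ps3E$ as the limit for $s\to3^-$. In Section~\ref{sec:radial}, we restate the result for the radial mean bodies of Gardner and Zhang \cite{GZ}. Our method treats the endpoint $s=3$ only. We have not been able to prove the first inequality in \eqref{eq:HL} for $1<s<3$.

\section{Preliminaries}

Unless stated otherwise, $n\ge3$. We write $d=n-1$, and $\pi_\xi$ is the orthogonal projection onto $\xi^\perp$.

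\subsection{Hypersurfaces}
A closed hypersurface is a $C^\infty$ immersion of a non-empty compact $d$-dimensional manifold $M$ without boundary. Integrals over $M$ and its subsets refer to the induced metric, so multiplicities are counted. The normal $\nu$ and the shape operator $A=\mathrm D\nu$ are defined locally up to a common sign, on which none of our formulas depends.

At $x\in\Gamma_\xi$, the vector $\xi$ is tangent to $M$, and the gradient of $\ip\nu\xi$ is $A\xi$. We call $\xi\in\sn$ \emph{regular} if $A\xi\ne0$ on all of $\Gamma_\xi$. Then $\Gamma_\xi$ is a compact smooth hypersurface of $M$, and we equip it with the measure
\[
\mathrm d\lambda_\xi=|A\xi|^{-1}\dd\Hm^{n-2}.
\]
The restriction of $\pi_\xi$ to $T_xM$ is the orthogonal projection along $\xi$, and $A\xi$ is normal to $\Gamma_\xi$ in $M$. Hence
\begin{equation}\label{eq:jac}
\pi_\xi\text{ maps }T_x\Gamma_\xi\text{ into }\xi^\perp\cap\nu^\perp\text{ with Jacobian }\frac{|\ip{A\xi}\xi|}{|A\xi|}.
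\end{equation}

The unit tangent bundle $\{(x,\xi):\ip{\nu(x)}\xi=0\}$ is a hypersurface of $M\times\sn$ with normal vector $(A\xi,\nu)$. Its projections to $\sn$ and to $M$ have the Jacobians $|A\xi|(1+|A\xi|^2)^{-1/2}$ and $(1+|A\xi|^2)^{-1/2}$. So the regular directions are the regular values of the first projection. By compactness and Sard's theorem, they form an open set of full measure. Applying the co-area formula to both projections gives
\begin{equation}\label{eq:fubini}
\int_\sn\psi(\xi)\,\|\xi\|_{\Ps3M}^3\dd\xi=\int_M\int_{\sn\cap T_xM}\psi(\xi)\ip{A\xi}\xi^2\dd\xi\dd x
\end{equation}
for every Borel function $\psi\ge0$.

\subsection{Star-shaped sets}
A star-shaped set $L$ with measurable gauge function $\|\cdot\|_L$ has the radial function $\rho_L=1/\|\cdot\|_L$ and the volume $|L|=\frac1n\int_\sn\rho_L^n\dd\xi$. It is a star body if $\rho_L$ is positive and continuous. For a star body $K$ and $0<|L|<\infty$, H\"older's inequality gives the dual mixed volume inequality
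\begin{equation}\label{eq:dual}
\frac1n\int_\sn\rho_K(\xi)^{n+3}\|\xi\|_L^3\dd\xi\ge|K|^{\frac{n+3}n}|L|^{-\frac3n},
\end{equation}
with equality precisely if $\rho_K/\rho_L$ is constant almost everywhere.

\subsection{Convex bodies and projection bodies}
We refer to \cite{Schneider} for the following facts. The support function $h_Z$ of an origin-symmetric convex body $Z$ has a second-order Taylor expansion at almost every $\xi\in\sn$. The curvature function
\[
f_Z(\xi)=\det\big(\mathrm D^2h_Z(\xi)|_{\xi^\perp}\big)
\]
is the density of the absolutely continuous part of the surface area measure of $Z$. Therefore,
\begin{equation}\label{eq:vol}
\frac1n\int_\sn h_Zf_Z\dd\xi\le|Z|.
\end{equation}
The polar body $Z^*$ has the gauge function $h_Z$. The Blaschke--Santal\'o inequality states that
\begin{equation}\label{eq:BS}
|Z|\,|Z^*|\le\omega_n^2,
\end{equation}
with equality precisely for ellipsoids.

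The projection body $\Pi M$ of a closed hypersurface is defined by
\[
h_{\Pi M}(\xi)=\frac12\int_M|\ip\nu\xi|\dd x .
\]
This function is positive for $\xi\ne0$, because $\nu$ is parallel to $\xi$ at a point where $\ip x\xi$ is maximal. So $\Pi M$ is an origin-symmetric convex body, and $\Pp M$ is its polar. We have $\Pi B^n=\omega_dB^n$. For a smooth bounded domain $E$, the Petty projection inequality in Zhang's form \cite{Zhang} is
\begin{equation}\label{eq:petty}
\Big(\frac{|E|}{|B^n|}\Big)^{\frac{n-1}n}\le\Big(\frac{|\Pp E|}{|\Pp B^n|}\Big)^{-\frac1n}.
\end{equation}

\subsection{Functions of bounded variation}
For $v\in L^1(\R^d)$, let $V(v)$ be the supremum of $\int v\operatorname{div}Y\dd z$ over smooth compactly supported vector fields with $|Y|\le1$. If $v$ takes values in $\{0,1,2,\dots\}$, then $v^{d/(d-1)}\ge v$. Thus the sharp Sobolev inequality on $BV(\R^d)$ gives
\begin{equation}\label{eq:iso}
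V(v)\ge d\,\omega_d^{1/d}\Big(\int_{\R^d}v\dd z\Big)^{\frac{d-1}d}.
\end{equation}
If there is equality and $v$ is non-zero, then $v$ takes only the values $0$ and $1$ almost everywhere. By the equality case of the isoperimetric inequality \cite[Chapter 14]{Maggi}, it is then the indicator function of a ball, up to a null set.

\section{Polar projection bodies of order three}\label{sec:bodies}

The right side of \eqref{eq:def} is homogeneous of degree three in $\xi$ and does not change when $M$ is translated. It is finite and continuous on the set of regular directions, so $|\Ps3M|>0$. For the ball and $\xi\in\sn$,
\begin{equation}\label{eq:ball}
\|\xi\|_{\Ps3B^n}^3=d\,\omega_d,\qquad|\Ps3B^n|^{-3/n}=d\,\omega_d\,\omega_n^{-3/n}.
\end{equation}

\begin{proposition}\label{prop:affine}
For $\phi\in\mathrm{GL}(n)$ and $\xi\ne0$,
\[
\|\phi\xi\|_{\Ps3(\phi M)}^3=|\det\phi|\,\|\xi\|_{\Ps3M}^3 .
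\]
In particular, $\Ps3(\phi M)=\phi\,\Ps3M$ if $|\det\phi|=1$.
\end{proposition}

\begin{proof}
Write a small embedded piece of $M$ as $\{F=0\}$ with $\nabla F\ne0$. On this piece, $\Gamma_\xi=\{F=\partial_\xi F=0\}$. Along $\Gamma_\xi$, the component of $\nabla\partial_\xi F$ tangent to $M$ is $\pm|\nabla F|A\xi$. Hence $|\partial_\xi^2F|=|\nabla F||\ip{A\xi}\xi|$ and $|\nabla F\wedge\nabla\partial_\xi F|=|\nabla F|^2|A\xi|$. On the part of $\Gamma_\xi$ where $\partial_\xi^2F\ne0$, which is the only part that contributes to \eqref{eq:def}, we obtain
\begin{equation}\label{eq:leray}
\frac{\ip{A\xi}\xi^2}{|A\xi|}\dd\Hm^{n-2}=\frac{(\partial_\xi^2F)^2}{|\nabla F\wedge\nabla\partial_\xi F|}\dd\Hm^{n-2}.
\end{equation}
By the co-area formula, this measure is locally the weak limit, as $\varepsilon\to0$, of
\[
(2\varepsilon)^{-2}(\partial_\xi^2F)^2\,1_{\{|F|<\varepsilon,\ |\partial_\xi F|<\varepsilon\}}\dd x .
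\]
If $F$ and $\xi$ are replaced by $F\circ\phi^{-1}$ and $\phi\xi$, then the last measure is replaced by $|\det\phi|$ times its image under $\phi$. A partition of unity on $M$ completes the proof.
\end{proof}

The same argument gives the familiar rule $h_{\Pi(\phi M)}(\phi\xi)=|\det\phi|\,h_{\Pi M}(\xi)$. So the first two terms in \eqref{eq:main} are both multiplied by $|\det\phi|^{(n-3)/n}$ when $M$ is replaced by $\phi M$.

For a symmetric operator $A$ on $\R^d$, the mean of $\ip{A\xi}\xi^2$ over the unit sphere is $(H^2+2|A|^2)/(d(d+2))$. Hence \eqref{eq:fubini} gives
\begin{equation}\label{eq:mean}
\int_\sn\|\xi\|_{\Ps3M}^3\dd\xi=\frac{\omega_d}{n+1}\int_M\big(H^2+2|A|^2\big)\dd x .
\end{equation}

We can now justify the comparison made after Theorem~\ref{thm:main}. Fix a small $\varepsilon>0$. In the cap of radius $\varepsilon$ about $e_n$, write $\sn$ as a graph and add to it $\varepsilon\delta\,\eta\sin(x_1/\delta)$, where $0\le\eta\le1$ is a fixed non-zero cut-off function supported in the cap and $\delta$ is small. Call the resulting hypersurface $M_\delta$. Its normals in the cap are within $C\varepsilon$ of $e_n$, so the gauge \eqref{eq:def} is unchanged for unit vectors with $|\ip\xi{e_n}|>C\varepsilon$. The middle term of \eqref{eq:main} is therefore at most $1+O(\varepsilon)$, while the last term tends to infinity as $\delta\to0$.

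The unchanged part of the sphere also gives $\|\xi\|_{\Ps3M_\delta}\ge c|\xi|$ for all $\xi$, with $c>0$ independent of $\delta$. By \eqref{eq:mean} and Proposition~\ref{prop:affine}, the last term for $\phi M_\delta$ with $\phi\in\mathrm{SL}(n)$ is at least a constant multiple of $\|\phi^{-1}\|^3$. For $\phi$ in a compact set, it is comparable to the last term for $M_\delta$. Hence its infimum over $\mathrm{SL}(n)$ tends to infinity as well.

\section{The limit case $s\to3^-$ of fractional polar projection bodies}\label{sec:limit}

Let $E$ be a convex body whose boundary is smooth and has positive Gauss curvature. For $\xi\in\sn$ and $y\in\pi_\xi E$, let $\ell_\xi(y)$ be the length of $E\cap(y+\R\xi)$. Since $|E\triangle(E+t\xi)|=2\int_{\pi_\xi E}\min\{\ell_\xi,t\}\dd y$, definition \eqref{eq:frac} becomes
\begin{equation}\label{eq:chord}
\|\xi\|_{\Ps sE}^s=\frac2{s\,|1-s|}\int_{\pi_\xi E}\ell_\xi(y)^{1-s}\dd y .
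\end{equation}
The proof below shows that the integral is finite for $s<3$. We take \eqref{eq:chord} as the definition of $\Ps sE$ for $1<s<3$. Up to sign, it is the analytic continuation of \eqref{eq:frac}.

\begin{theorem}\label{thm:limit}
For $E$ as above and uniformly in $\xi\in\sn$,
\[
\lim_{s\to3^-}(3-s)\|\xi\|_{\Ps sE}^s=\frac1{12}\|\xi\|_{\Ps3E}^3 .
\]
Moreover,
\[
\lim_{s\to3^-}(3-s)|\Ps sE|^{-s/n}=\frac1{12}|\Ps3E|^{-3/n}.
\]
\end{theorem}

\begin{proof}
All estimates below are uniform in $\xi$. Let $P=\pi_\xi E$, and let $w(t)$ be the measure of $\{y\in P:\ell_\xi(y)\le t\}$. A ball of some radius $r>0$ rolls freely in $E$, and its projection rolls freely in $P$. Hence the points of $P$ at distance $\delta<r$ from $\partial P$ can be written uniquely as $y=\pi_\xi x-\delta\nu(x)$ with $x\in\Gamma_\xi$, where $\nu$ is the outer normal. The Jacobian of this parametrization by $\partial P\times[0,r)$ is $1+O(\delta)$. The rolling ball shows that $\ell_\xi(y)\ge2\sqrt{r\delta}$ at these points and that $\ell_\xi\ge2r$ at all other points of $P$. So for small $t$, only points with $\delta=O(t^2)$ contribute to $w(t)$.

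In the plane through $x$ spanned by $\xi$ and $\nu(x)$, the boundary of $E$ is locally the graph of $\tau\mapsto-\frac12\ip{A\xi}\xi\tau^2+O(\tau^3)$. Thus
\[
\ell_\xi(y)^2=\frac{8\delta}{\ip{A\xi}\xi}\big(1+O(\sqrt\delta)\big).
\]
Integrating over $\partial P$ and using \eqref{eq:jac}, we obtain
\[
w(t)=\frac{t^2}8\int_{\Gamma_\xi}\ip{A\xi}\xi^2\dd\lambda_\xi+O(t^3)=\frac{t^2}8\|\xi\|_{\Ps3E}^3+O(t^3).
\]
The function $w$ is bounded, and $\int_P\ell_\xi^{1-s}\dd y=(s-1)\int_0^\infty t^{-s}w(t)\dd t$ for $s>1$. Therefore $(3-s)\int_P\ell_\xi^{1-s}\dd y$ tends to $\frac14\|\xi\|_{\Ps3E}^3$, which gives the first limit. The convergence is uniform and the limit is positive and continuous, so the second limit follows.
\end{proof}

\section{A Monge--Amp\`ere inequality for projection bodies}

The following estimate is the core of the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:MA}
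Let $M$ be a closed hypersurface. For almost every $\xi\in\sn$, we have $f_{\Pi M}(\xi)>0$ and
\begin{equation}\label{eq:MA}
\|\xi\|_{\Ps3M}^3\,f_{\Pi M}(\xi)^{\frac1d}\ge d\,\omega_d^{\frac2d}\,h_{\Pi M}(\xi)^{\frac{2(d-1)}d}.
\end{equation}
If $\Pi M$ is a ball and equality holds for almost every $\xi$, then $M$ is embedded as a round sphere.
\end{theorem}

We need two lemmas. For a regular direction $\xi$, define a symmetric operator on $\xi^\perp$ by
\[
Q_\xi=\int_{\Gamma_\xi}\nu\otimes\nu\dd\lambda_\xi .
\]

\begin{lemma}\label{lem:hess}
Let $\xi$ be regular. Then $Q_\xi$ is positive definite. If $h_{\Pi M}$ has a second-order Taylor expansion at $\xi$, then $\mathrm D^2h_{\Pi M}(\xi)|_{\xi^\perp}=Q_\xi$.
\end{lemma}

\begin{proof}
Let $b\in\xi^\perp$ be a unit vector. At a point of $M$ where $\ip xb$ is maximal, $\nu=\pm b$. This point lies in $\Gamma_\xi$, so $\ip{Q_\xi b}b>0$ by continuity.

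Write $h=h_{\Pi M}$. Since $\frac12(|a+c|+|a-c|)-|a|=(|c|-|a|)_+$ for $a,c\in\R$, we have for $t>0$,
\[
h(\xi+tb)+h(\xi-tb)-2h(\xi)=\int_M\big(t|\ip\nu b|-|\ip\nu\xi|\big)_+\dd x .
\]
The integrand vanishes where $|\ip\nu\xi|\ge t$. Near each point of $\Gamma_\xi$, use $\ip\nu\xi$ as one of the coordinates, and substitute $\ip\nu\xi=t\tau$. The gradient of this coordinate on $\Gamma_\xi$ is $A\xi$, so the integral equals
\[
t^2\int_{\Gamma_\xi}\int_\R\big(|\ip\nu b|-|\tau|\big)_+\dd\tau\dd\lambda_\xi+o(t^2)=t^2\ip{Q_\xi b}b+o(t^2).\qedhere
\]
\end{proof}

Let $u_\xi(y)$ be half the number of points of $M$ that $\pi_\xi$ maps to $y\in\xi^\perp$.

\begin{lemma}\label{lem:contour}
Let $\xi$ be regular. Then $u_\xi$ is integer-valued almost everywhere, and $\int_{\xi^\perp}u_\xi\dd y=h_{\Pi M}(\xi)$. For every smooth compactly supported vector field $X$ on $\xi^\perp$,
\[
\Big|\int_{\xi^\perp}u_\xi\operatorname{div}X\dd y\Big|\le\int_{\Gamma_\xi}|\ip{X(\pi_\xi x)}{\nu(x)}|\,|\ip{A\xi}\xi|\dd\lambda_\xi(x).
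\]
\end{lemma}

\begin{proof}
The map $\pi_\xi:M\to\xi^\perp$ has the Jacobian $|\ip\nu\xi|$, so the area formula gives the integral of $u_\xi$. The critical values form the null set $\pi_\xi(\Gamma_\xi)$. As $M$ is compact, the map is not onto, and its degree modulo two is zero \cite[\S4]{Milnor}. Thus every regular value has an even number of preimages.

Cut $M$ open along $\Gamma_\xi$. This gives a compact manifold $\hat M$ whose boundary covers $\Gamma_\xi$ twice. In the interior of $\hat M$, the map $\pi_\xi$ is a local diffeomorphism, and we orient $\hat M$ so that it preserves orientation. Let $\beta$ be the contraction of the volume form of $\xi^\perp$ with $X$. By the area formula and Stokes' theorem,
\[
2\int_{\xi^\perp}u_\xi\operatorname{div}X\dd y=\int_{\hat M}\pi_\xi^*\mathrm d\beta=\int_{\partial\hat M}\pi_\xi^*\beta .
\]
By \eqref{eq:jac}, the absolute value of $\pi_\xi^*\beta$ on $\Gamma_\xi$ has the density $|\ip X\nu|\,|\ip{A\xi}\xi|/|A\xi|$ with respect to $\Hm^{n-2}$. Each point of $\Gamma_\xi$ occurs twice in $\partial\hat M$, and the claim follows.
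\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MA}]
Let $\xi$ be a regular direction at which $h_{\Pi M}$ has a second-order Taylor expansion. By Lemma~\ref{lem:hess}, $f_{\Pi M}(\xi)=\det Q_\xi>0$. Set $T=Q_\xi^{-1/2}$ and $v(z)=u_\xi(Tz)$ for $z\in\xi^\perp$. Given a test field $Y$ with $|Y|\le1$, apply Lemma~\ref{lem:contour} to $X(y)=TY(T^{-1}y)$. We have $\operatorname{div}X(y)=\operatorname{div}Y(T^{-1}y)$ and $|\ip X\nu|\le|T\nu|$. Therefore
\[
(\det T)\,V(v)\le\int_{\Gamma_\xi}|T\nu|\,|\ip{A\xi}\xi|\dd\lambda_\xi .
\]
The choice of $T$ gives
\[
\int_{\Gamma_\xi}|T\nu|^2\dd\lambda_\xi=\operatorname{tr}(TQ_\xi T)=d .
\]
So by the Cauchy--Schwarz inequality and \eqref{eq:def},
\begin{equation}\label{eq:upper}
(\det T)^2\,V(v)^2\le d\,\|\xi\|_{\Ps3M}^3 .
\end{equation}
On the other hand, $v$ is integer-valued and has the integral $h_{\Pi M}(\xi)/\det T$. Hence \eqref{eq:iso} gives
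\begin{equation}\label{eq:lower}
(\det T)^2\,V(v)^2\ge d^2\,\omega_d^{\frac2d}\,(\det T)^{\frac2d}\,h_{\Pi M}(\xi)^{\frac{2(d-1)}d}.
\end{equation}
Since $(\det T)^2=1/f_{\Pi M}(\xi)$, inequalities \eqref{eq:upper} and \eqref{eq:lower} imply \eqref{eq:MA}.

Now suppose that $h_{\Pi M}=\omega_dr^d$ on $\sn$ for some $r>0$, and that equality holds in \eqref{eq:MA} almost everywhere. Then $T$ is a multiple of the identity, and there is equality in \eqref{eq:lower}. So for almost every $\xi$, the function $u_\xi$ agrees almost everywhere with the indicator function of a ball, whose radius is $r$ by Lemma~\ref{lem:contour}. The set $\pi_\xi(M\setminus\Gamma_\xi)$ is open, is dense in $\pi_\xi(M)$, and agrees with $\{u_\xi>0\}$ up to a null set. Hence $\pi_\xi(M)$ is a closed ball of radius $r$.

Let $C$ be the convex hull of the image of $M$. By continuity, every projection $\pi_\xi C$ is a ball of radius $r$. Thus $h_C-r|\cdot|$ is linear on every hyperplane through the origin. Since $n\ge3$, any two vectors lie in such a hyperplane, so $h_C-r|\cdot|$ is linear and $C$ is a ball of radius $r$. Every point of $\partial C$ is extreme and therefore belongs to the image of $M$.

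Integrating the definition of $h_{\Pi M}$ over $\sn$ shows that the area of $M$ is $n\omega_nr^d$, which is the area of $\partial C$. So the open subset of $M$ that is mapped into the interior of $C$ has area zero and is empty. The immersion is therefore a covering of $\partial C$, and equality of the areas shows that it has one sheet.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first prove a stronger inequality. Let
\[
\alpha=\frac n{3(n-1)},
\]
and note that $0<\alpha\le\frac12$ because $n\ge3$.

\begin{proposition}\label{prop:strong}
For every closed hypersurface $M$,
\[
\frac{|\Ps3M|}{|\Ps3B^n|}\le\Big(\frac{|\Pi M|}{|\Pi B^n|}\Big)^{\alpha}\Big(\frac{|\Pp M|}{|\Pp B^n|}\Big)^{1-\alpha}.
\]
Equality implies that there is equality in \eqref{eq:MA} for almost every $\xi$.
\end{proposition}

\begin{proof}
On $\sn$, consider the functions
\[
W=\frac{\|\cdot\|_{\Ps3M}^3}{d\,\omega_d},\qquad h=\frac{h_{\Pi M}}{\omega_d},\qquad g=\frac{f_{\Pi M}}{\omega_d^d},
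\]
all of which equal $1$ for the unit sphere. Inequality \eqref{eq:MA} says that $W\ge h^{2(d-1)/d}g^{-1/d}$. Since $\alpha=n/(3d)$ and $(2n-3)\alpha=n(1-\alpha)$, we obtain
\[
W^{-n/3}\le g^\alpha h^{-2(n-2)\alpha}=(gh)^\alpha\,(h^{-n})^{1-\alpha}
\]
almost everywhere. Take means over $\sn$ and apply H\"older's inequality. The means of $W^{-n/3}$ and $h^{-n}$ are $|\Ps3M|/|\Ps3B^n|$ and $|\Pp M|/|\Pp B^n|$. By \eqref{eq:vol}, the mean of $gh$ is at most $|\Pi M|/|\Pi B^n|$. This proves the inequality. All these means are finite, so equality forces equality almost everywhere in the pointwise estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:BS}, we have $|\Pi M||\Pp M|\le|\Pi B^n||\Pp B^n|$. Hence Proposition~\ref{prop:strong} gives
\begin{equation}\label{eq:first}
\frac{|\Ps3M|}{|\Ps3B^n|}\le\Big(\frac{|\Pp M|}{|\Pp B^n|}\Big)^{1-2\alpha}=\Big(\frac{|\Pp M|}{|\Pp B^n|}\Big)^{\frac{n-3}{3(n-1)}},
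\end{equation}
which is the first inequality.

There is equality for the unit sphere and hence, by Proposition~\ref{prop:affine} and the remark following it, for all ellipsoids. Conversely, suppose that there is equality. Since $\alpha>0$, there is equality in \eqref{eq:BS}, so $\Pi M$ is an ellipsoid. After applying a linear map to $M$, we may assume that $\Pi M$ is a ball. There is also equality in Proposition~\ref{prop:strong}, and Theorem~\ref{thm:MA} shows that $M$ is embedded as a round sphere.

For the second inequality, let $W$ be as above. The middle term of \eqref{eq:main} is the power mean of $W$ with exponent $-n/3$. By \eqref{eq:mean}, the last term is the arithmetic mean of $W$. The inequality and its equality case follow from Jensen's inequality.
\end{proof}

\section{Affine isoperimetric and Sobolev inequalities of order three}

Theorem~\ref{thm:main} yields the analogue of \eqref{eq:HL} for $s=3$, together with an anisotropic Willmore inequality.

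\begin{theorem}\label{thm:iso}
For a smooth bounded domain $E\subset\R^n$, not necessarily connected,
\begin{equation}\label{eq:iso3}
|E|^{\frac{n-3}n}\le\frac{\omega_n}{(n-1)\omega_{n-1}}\,|\Ps3E|^{-\frac3n},
\end{equation}
with equality precisely if $E$ is an ellipsoid. For every star body $K$,
\[
\int_{\partial E}\int_{K\cap T_x\partial E}\ip{Az}z^2\dd z\dd x\ge\frac{n(n-1)\omega_{n-1}}{(n+3)\,\omega_n}\,|K|^{\frac{n+3}n}|E|^{\frac{n-3}n},
\]
with equality precisely if $K$ is a centered ellipsoid and $E$ is homothetic to $K$.
\end{theorem}

\begin{proof}
Raise \eqref{eq:petty} to the non-negative power $(n-3)/(n-1)$, combine it with the first inequality in \eqref{eq:main}, and insert \eqref{eq:ball}. This gives \eqref{eq:iso3}. Equality holds for ellipsoids, and it forces equality in the first inequality of \eqref{eq:main}.

By polar coordinates in $T_x\partial E$ and \eqref{eq:fubini}, the double integral equals
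\[
\frac1{n+3}\int_\sn\rho_K(\xi)^{n+3}\|\xi\|_{\Ps3E}^3\dd\xi .
\]
Now apply \eqref{eq:dual} and \eqref{eq:iso3}. For the equality case, note that by Proposition~\ref{prop:affine}, the body $\Ps3E$ of an ellipsoid $E$ is a centered ellipsoid homothetic to $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sob}]
By Sard's theorem, for almost every $t\in(0,\|f\|_\infty)$, the set $E_t=\{|f|>t\}$ is a smooth bounded domain with boundary $\{|f|=t\}$. Fix $\xi\in\sn$, and consider the smooth hypersurface $N=\{\partial_\xi f=0,\ \partial_\xi^2f\ne0\}$. The Jacobian of $\pi_\xi$ on $N$ is $|\partial_\xi^2f|/|\nabla\partial_\xi f|$. So by the area formula,
\[
\|\xi\|_{\Ps3f}^3=\int_N\frac{(\partial_\xi^2f)^2}{|\nabla\partial_\xi f|}\dd\Hm^{n-1}.
\]
The gradient of $f$ along $N$ has the length $|\nabla f\wedge\nabla\partial_\xi f|/|\nabla\partial_\xi f|$. The co-area formula on $N$ and \eqref{eq:leray} therefore give
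\[
\|\xi\|_{\Ps3f}^3\ge\int_0^{\|f\|_\infty}\|\xi\|_{\Ps3E_t}^3\dd t .
\]
By Minkowski's integral inequality for the negative exponent $-n/3$ and by \eqref{eq:iso3},
\[
|\Ps3f|^{-\frac3n}\ge\int_0^{\|f\|_\infty}|\Ps3E_t|^{-\frac3n}\dd t\ge\frac{(n-1)\omega_{n-1}}{\omega_n}\int_0^{\|f\|_\infty}|E_t|^{\frac{n-3}n}\dd t .
\]
The last integral equals $\|f\|_\infty$ for $n=3$. For $n>3$, it is at least $\|f\|_{n/(n-3)}$, by the triangle inequality applied to $|f|=\int_0^\infty1_{E_t}\dd t$. This proves the first inequality.

To see that the constant is optimal, let $f(x)=\varphi(|x|)$, where $\varphi$ is smooth and non-increasing, equals $1$ on $[0,1]$, and vanishes on $[1+\varepsilon,\infty)$. Here $\varphi''$ vanishes wherever $\varphi'$ does, so $N\subset\xi^\perp$ and
\[
\|\xi\|_{\Ps3f}^3=d\,\omega_d\int_0^\infty|\varphi'(r)|\,r^{n-3}\dd r .
\]
As $\varepsilon\to0$, both sides of the first inequality tend to $\omega_n^{(n-3)/n}$.

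For the second inequality, let $q(t)=f(y+t\xi)$, and let $t_1<\dots<t_m$ be any critical points of $q$. By Rolle's theorem, $q''$ has a zero between any two consecutive ones. Since $q$ has compact support, $q''$ also has zeros to the left of $t_1$ and to the right of $t_m$. Hence $2\sum_i|q''(t_i)|\le\int_\R|q'''|\dd t$. Integration over $y\in\xi^\perp$ gives $\|\xi\|_{\Ps3f}^3\le\frac12\|\partial_\xi^3f\|_1$, which completes the proof.
\end{proof}

\section{Radial mean bodies}\label{sec:radial}

For a convex body $E$ and $p>-1$, $p\ne0$, the radial $p$-th mean body of Gardner and Zhang \cite{GZ} satisfies
\[
\rho_{\mathrm R_pE}(\xi)^p=\frac1{(p+1)|E|}\int_{\pi_\xi E}\ell_\xi(y)^{p+1}\dd y .
\]
The factor $p+1$ cancels in the affine invariant
\[
r_p(E)=\frac{|\mathrm R_pE|/|E|}{|\mathrm R_pB^n|/|B^n|}.
\]
Consequently, $r_p(E)$ is also defined for $-3<p\le-1$ if $\partial E$ is smooth with positive Gauss curvature. The Petty projection inequality states that $r_{-1}(E)\le1$. Haddad and Ludwig \cite{HL} proved that $r_p(E)\le1$ for $-1<p<n$. The next result treats the lower end of the extended range.

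\begin{theorem}
Let $n\ge3$, and let $E\subset\R^n$ be a convex body whose boundary is smooth and has positive Gauss curvature. Then
\[
\lim_{p\to-3^+}r_p(E)\le r_{-1}(E)^{\frac{n-3}{3(n-1)}}\le1,
\]
with equality in the first inequality if and only if $E$ is an ellipsoid.
\end{theorem}

\begin{proof}
By scaling, we may assume that $|E|=|B^n|$. Then $r_{-1}(E)=|\Pp E|/|\Pp B^n|$, and \eqref{eq:chord} gives $r_{-s}(E)=|\Ps sE|/|\Ps sB^n|$ for $1<s<3$. By Theorem~\ref{thm:limit}, the last quotient tends to $|\Ps3E|/|\Ps3B^n|$ as $s\to3^-$. The claim follows from \eqref{eq:first}, its equality case, and \eqref{eq:petty}.
\end{proof}

In the plane, this endpoint is classical. Let $n=2$, and let $\kappa(\theta)$ be the curvature of $\partial E$ at the point with outer normal $\theta$. Then \eqref{eq:def} and the convexity of $t\mapsto t^{-2/3}$ give
\[
|\Ps3E|=\frac12\int_{\mathbb S^1}\big(\kappa(\theta)+\kappa(-\theta)\big)^{-2/3}\dd\theta\le2^{-5/3}\int_{\partial E}\kappa^{1/3}\dd x,
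\]
with equality for centrally symmetric $E$. For such bodies, \eqref{eq:iso3} with $n=2$ is exactly Blaschke's affine isoperimetric inequality $(\int_{\partial E}\kappa^{1/3}\dd x)^3\le8\pi^2|E|$. Whether $r_p(E)\le1$ holds throughout $-3<p<-1$ is left open here.

\begin{thebibliography}{99}

\bibitem{Abas} O. Abas, \emph{Mean shadows of Borel sets: sharp stability and Petty's projection inequality}, arXiv:2612.37526.

\bibitem{CM} J. S. Case and D. Mengesha, \emph{The sharp $L^2$-Michael--Simon inequality}, arXiv:2610.12309.

\bibitem{DW} J. Dai and T. Wang, \emph{Overdetermined affine elliptic problems and characterizations of ellipsoids}, arXiv:2611.40385.

\bibitem{GZ} R. J. Gardner and G. Zhang, \emph{Affine inequalities and radial mean bodies}, Amer. J. Math. \textbf{120} (1998), 505--528.

\bibitem{HL} J. Haddad and M. Ludwig, \emph{Affine fractional Sobolev and isoperimetric inequalities}, J. Differential Geom. \textbf{129} (2025).

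\bibitem{Langharst} D. Langharst, \emph{Convexity of radial mean bodies via an extension of Ball's bodies}, arXiv:2603.14134.

\bibitem{Lutwak} E. Lutwak, \emph{The Brunn--Minkowski--Firey theory II: Affine and geominimal surface areas}, Adv. Math. \textbf{118} (1996), 244--294.

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{Milnor} J. Milnor, \emph{Topology from the Differentiable Viewpoint}, University Press of Virginia, 1965.

\bibitem{OS} J. O'Hara and G. Solanes, \emph{Regularized Riesz energies of submanifolds}, Math. Nachr. \textbf{291} (2018), 1356--1373.

\bibitem{Petty} C. M. Petty, \emph{Isoperimetric problems}, Proc. Conf. on Convexity and Combinatorial Geometry (Univ. Oklahoma, 1971), 26--41.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

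\bibitem{WY} E. Werner and D. Ye, \emph{New $L_p$ affine isoperimetric inequalities}, Adv. Math. \textbf{218} (2008), 762--780.

\bibitem{Willmore} T. J. Willmore, \emph{Note on embedded surfaces}, An. \c Sti. Univ. ``Al. I. Cuza'' Ia\c si Sec\c t. I a Mat. \textbf{11B} (1965), 493--496.

\bibitem{Zhang} G. Zhang, \emph{The affine Sobolev inequality}, J. Differential Geom. \textbf{53} (1999), 183--202.

\end{thebibliography}
\end{document}
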